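\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Om}{\Omega}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[One-sided stability for power costs]{One-sided stability of the regularity of optimal transport for power costs}
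\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_p$ be the optimal map for the cost $|x-y|^p$ between positive H\"older densities on two uniformly convex domains in $\R^n$, or on the flat torus. For $p$ near $2$, the map is known to be regular when the domains are a positive distance apart. We remove this hypothesis and find that the answer depends on the sign of $p-2$. For $p$ slightly below $2$, and in every dimension, $T_p$ is a bi-Lipschitz homeomorphism up to the boundary. For $p$ slightly above $2$, the outcome is governed by the fixed points of the Brenier map. Interior sources and sinks are harmless, while a single saddle makes the Lipschitz constant of $T_p$ blow up as $p\downarrow2$, and in the plane makes $T_p$ discontinuous. On the two-dimensional torus this happens for an open and dense set of smooth densities. The proofs rest on an explicit differential equation that describes how the slope of $T_p$ changes with the scale near a fixed point.
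\end{abstract}

\maketitle

\section{Introduction}

For the quadratic cost, the optimal map between positive H\"older densities on smooth, uniformly convex domains is a diffeomorphism \cite{Caffarelli92,Caffarelli96}. For other costs, a conclusion of this kind for all data requires the weak Ma--Trudinger--Wang (MTW) condition \cite{MTW,Loeper}, which fails for $|x-y|^p$ whenever $p>1$ and $p\ne2$. Since these costs define the Wasserstein distances, one would like to know at least whether, for fixed data, regularity survives a small change of the exponent.

Caffarelli, Gonz\'alez and Nguyen \cite{CGN} gave a positive answer in the interior, Chen and Figalli \cite{CF15} extended it to the boundary, and Abedin and Kitagawa \cite[Proposition 1.3]{AK} proved a counterpart for the parabolic optimal transport flow. In all three results the source and target must be a positive distance apart, so that $|x-y|^p/p$ is close to $|x-y|^2/2$ in $C^2$ or $C^4$. This excludes the most common situation, in which both measures live on the same set. On the diagonal the Hessian of the cost vanishes if $p>2$ and is infinite if $p<2$.

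This paper treats arbitrary relative positions of the domains. Throughout, $n\ge2$, and we are in one of two settings:
\begin{itemize}
\item $\Om,\Om^*\subset\R^n$ are bounded, $C^2$ and uniformly convex;
\item $\Om=\Om^*=\T^n$, with the flat distance in place of $|x-y|$.
\end{itemize}
We fix positive densities $\rho\in C^{\alpha}(\overline\Om)$ and $\rho^*\in C^\alpha(\overline{\Om^*})$ of equal mass, $0<\alpha<1$, and write $T_p$ for the optimal map with cost $|x-y|^p$. The Brenier map $T_2$ is a $C^1$ diffeomorphism of the closures with $DT_2$ symmetric and positive definite \cite{Caffarelli96,Cordero}. We call a fixed point $\bar x$ of $T_2$ a \emph{node} if $DT_2(\bar x)-I$ is positive or negative definite, and a \emph{saddle} if this matrix is invertible and indefinite.

\begin{Theorem}\label{thm:main}
There are constants $\e_0,C>0$, depending on the domains and densities, with the following properties.
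\begin{enumerate}[(i)]
\item If $2-\e_0<p\le2$, then $T_p$ is a homeomorphism of $\overline\Om$ onto $\overline{\Om^*}$, and
\[
C^{-1}|x-x'|\le|T_p(x)-T_p(x')|\le C|x-x'|\qquad\text{for all }x,x'\in\overline\Om.
\]
\item If every fixed point of $T_2$ in $\overline\Om$ is an interior node, the same holds for $2<p<2+\e_0$.
\end{enumerate}
Suppose on the other hand that $T_2$ has a saddle $\bar x\in\Om$, and let $U$ be any neighborhood of $\bar x$.
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item The Lipschitz constant of $T_p$ on $U$, which may be infinite, tends to infinity as $p\downarrow2$.
\item If $n=2$, then for every $p>2$ sufficiently close to $2$ the map $T_p$ has no continuous representative on $U$.
\end{enumerate}
\end{Theorem}

Part (i) makes no assumption on the fixed points. They may be degenerate, fill an open set, or lie on the boundary. If the fixed points of $T_2$ are interior and nondegenerate, parts (ii)--(iv) give a complete criterion for $p\downarrow2$: uniform Lipschitz bounds, and in the plane continuity itself, hold exactly when there is no saddle.

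\subsection{A Key Example}
Let $\Om$ be the unit disc, let $\Om^*$ be its image under $A=\diag(\lambda,1/\lambda)$ with $\lambda>1$, and let both densities equal $1$. Then $T_2(x)=Ax$, and the origin is a saddle. Hence the optimal map from a disc to a concentric ellipse of the same area is bi-Lipschitz for $p$ slightly below $2$, linear for $p=2$, and discontinuous for every $p$ slightly above $2$. On the torus, topology makes this the typical behavior.

\begin{Proposition}
For an open and dense set of pairs $(\rho,\rho^*)$ of positive probability densities in $C^\infty(\T^n)$, the map $T_2$ has a saddle. For such a pair the Lipschitz constant of $T_p$ stays bounded as $p\uparrow2$ and blows up as $p\downarrow2$. If $n=2$, then $T_p$ is discontinuous for all $p>2$ close enough to $2$.
\end{Proposition}

\begin{proof}
Write $T_2=x+\nabla u$ with $u$ smooth and periodic. The fixed points are the critical points of $u$, and $DT_2-I=D^2u$. If $u$ is a Morse function, the Morse inequalities provide a critical point of index one, which is a saddle. The Morse property is open, because $u$ depends continuously in $C^2$ on the densities. It is also dense. Indeed, a Morse function $\tilde u$ close to $u$ in $C^\infty$ is the potential for the source density $\rho^*(x+\nabla\tilde u)\det(I+D^2\tilde u)$, which is close to $\rho$.
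\end{proof}

\subsection{Remarks on the main theorem and proof strategy}
Put $\e=p-2$. Up to a scalar factor, the Hessian of the cost is $I+\e\, e\otimes e$, where $e$ is the direction of the displacement. Near a fixed point, $e$ oscillates by an amount of order one at every scale. The perturbation is therefore small at each scale, but not summable over the scales. The usual iteration shows that $T_p$ stays close to an affine map whose slope changes by $O(\e)$ at each step. It cannot show that the slopes remain bounded.

We compute this change to first order. If $A(r)$ is the slope at scale $r$ and $e^{s_1},\dots,e^{s_n}$ are its eigenvalues, then to leading order
\begin{equation}\label{eq:ODE}
\frac{ds_i}{d\log(1/r)}=\e\sum_j k_{ij}\sinh\frac{s_j-s_i}{2},
\end{equation}
where the $k_{ij}=k_{ji}$ are explicit and have the sign of $s_is_j$. For example, if $n=2$ and $s_1=-s_2=s$, the right side is $\frac\e2\sinh s$. For $p<2$, the $s_i$ of opposite signs attract each other, and this keeps $A(r)$ in a compact set. For $p>2$ they repel each other, so that a saddle becomes more and more eccentric. At a boundary point the slope follows a projection of the same vector field, and we find one Lyapunov function that serves for both. The precise form of \eqref{eq:ODE} is Proposition \ref{prop:drift}.

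All estimates are made on the displacement $y-x$, viewed as a function of the midpoint $(x+y)/2$. This function is Lipschitz whether or not $T_p$ is continuous. Discontinuities show up as holes in its domain of definition, and we include the measure of the holes in the excess. In the plane, if there are no holes, the Jacobian equation at a suitably weighted midpoint becomes linear. The growth of the eccentricity then continues until it contradicts the Lipschitz bound.

\subsection{Comments on related literature}

\subsubsection{Perturbations of MTW costs}
Besides \cite{CGN,CF15,AK}, stability of regularity under perturbations of the cost is studied in \cite{Warren,CF16}. These works concern nondegenerate costs. As in \cite{Warren,AK}, we obtain our a priori bound by showing that a certain range of eccentricities cannot be crossed. There the barrier comes from a maximum principle, whereas here it comes from the dynamics \eqref{eq:ODE}.

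\subsubsection{$\e$-regularity and power costs}
The estimates of Section \ref{sec:excess} are variants of the $\e$-regularity theory for nondegenerate costs \cite{DPF,GO,OPR,CF15,MO}. We prove them because we need linear control of the error for coefficients that are merely close to constants. The parametrization by midpoints is Minty's; see \cite{AA}, and \cite{MPW} for general costs. The inequality in Appendix \ref{app:det} is a quantitative form of McCann's displacement convexity \cite{McCann97}. For power costs, $L^\infty$ bounds were obtained in \cite{GM,GK}, linearization to the $p'$-Laplace equation in \cite{Koch}, and large-scale regularity in \cite{GKT}. Goldman and Koch \cite{GK} proved partial regularity away from the fixed points, and left the fixed points themselves as an open problem.

\subsubsection{Degenerate elliptic equations}
The asymmetry between $p<2$ and $p>2$ has a counterpart in the linearized problem. Planar $p$-harmonic functions are $C^2$ for $p<2$, but need not be $C^{1,1}$ for $p>2$ \cite{IM}; Goldman and Koch point to this fact as an obstacle. Lee and Lee \cite{LL} determined the optimal regularity of $p$-harmonic functions to first order at $p=2$ in every dimension. A related dichotomy for planar Monge--Amp\`ere equations appears in \cite{DS}. We do not use these results, since the displacement is not small compared to the scale in our problem.

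\subsection{Additional Remarks}

\begin{Remark}
In the situation of Theorem \ref{thm:main}(iv), the Kantorovich potential is not $C^1$. Thus no initial condition can make the parabolic flow converge to it in $C^1$, and the separation hypothesis in \cite[Proposition 1.3]{AK} cannot be dropped. For $p<2$, part (i) supplies a regular stationary state. We do not prove long-time regularity of the corresponding flow, which degenerates at critical points of the potential.
\end{Remark}

\begin{Remark}
We do not know whether part (iv) holds for every saddle when $n\ge3$. Discontinuities do occur in all dimensions: if the densities on $\T^n$ depend on two variables only, then $T_p$ is the planar optimal map in those variables and the identity in the others.
\end{Remark}

\subsection{Outline of the paper}
Section \ref{sec:prelim} introduces a class of almost monotone relations that contains the graph of $T_p$ and is stable under the changes of variables we need. Section \ref{sec:excess} proves excess estimates in this class. Section \ref{sec:slope} follows the slope through the scales, and Section \ref{sec:proof} contains the proof of Theorem \ref{thm:main}. Two elementary computations are placed in the appendices.

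\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and Setup}
Balls are denoted by $\Ball_r(m)$, and $\Ball_r=\Ball_r(0)$. For matrices, $\|\cdot\|$ is the operator norm, $Z:Z'=\tr(Z^TZ')$, and $|Z|^2=Z:Z$. We set
\[
X_S=I-\tfrac12S,\qquad Y_S=I+\tfrac12S.
\]
We always assume that $\e=p-2$ satisfies $|\e|\le\frac12$. Let $h(z)=|z|^p/p$. Then $D^2h(z)=|z|^{p-2}H(z)$ for $z\neq0$, where
\[
H(z)=I+\e\,\frac{z\otimes z}{|z|^2},\qquad\text{and we put }H(0)=I.
\]
On the torus we lift all objects periodically and read $\Om=\Om^*=\R^n$.

Let $u,v$ be a conjugate pair of Kantorovich potentials, so that $v(y)-u(x)\le h(y-x)$. They are Lipschitz, uniformly in $p$. Put
\[
\Gamma_p=\{(x,y)\in\overline\Om\times\overline{\Om^*}:\ v(y)-u(x)=h(y-x)\}.
\]
We use the following standard facts \cite{GMc,McCann01}. The set $\Gamma_p$ is closed and cyclically monotone for the cost, carries the optimal plan, and projects onto $\overline\Om$ and $\overline{\Om^*}$. If $u$ is differentiable at $x\in\Om$, then $x$ has exactly one partner $y=T_p(x)$, given by $\nabla h(y-x)=\nabla u(x)$. The same is true with the roles of $x$ and $y$ exchanged. In particular, if $T_p$ has a continuous representative on an open set $U$, then $u\in C^1(U)$, and over $U$ the set $\Gamma_p$ is the graph of this representative.

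\begin{Lemma}\label{lem:conv}
As $p\to2$, we have $\sup_{(x,y)\in\Gamma_p}|y-T_2(x)|\to0$.
\end{Lemma}

\begin{proof}
Along subsequences, the normalized potentials converge uniformly to optimal potentials for $p=2$. So a limit $(x,y)$ of points of $\Gamma_p$ satisfies $(x-x')\cdot(y-T_2(x'))\ge0$ for all $x'\in\overline\Om$. Write $y=T_2(x'')$ and take $x'=(x+x'')/2$. Since $T_2$ is strictly monotone, we get $x''=x$.
\end{proof}

\subsection{Almost Monotone Relations}
Let $\Gamma\subset\R^n\times\R^n$ be closed, and suppose that for some $\theta\le\frac13$,
\begin{equation}\label{AM}\tag{Mon}
(x-x')\cdot(y-y')\ge-\theta|x-x'|\,|y-y'|\qquad\text{for all }(x,y),(x',y')\in\Gamma.
\end{equation}
Expanding the squares shows that $V=y-x$ is a $3$-Lipschitz function of $m=(x+y)/2$ on the closed set $M$ of midpoints. We extend $V$ to a $3$-Lipschitz map on $\R^n$ by Kirszbraun's theorem, and put $x(m)=m-V(m)/2$ and $y(m)=m+V(m)/2$ for all $m$.

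\begin{Definition}
Let $G$ be a matrix-valued function and $\kappa$ a positive function on $\Gamma$. We call $\Gamma$ a \emph{transport relation with coefficients $(G,\kappa)$} if, in addition to \eqref{AM},
\begin{enumerate}[(i)]
\item almost every $x\in\R^n$ and almost every $y\in\R^n$ has at most one partner in $\Gamma$;
\item for almost every $m\in M$, the matrix $S=DV(m)$ satisfies
\begin{equation}\label{EQ}\tag{Eq}
X_S^T\,G\,Y_S\ \text{ is symmetric and nonnegative},\qquad\det Y_S=\kappa\det X_S.
\end{equation}
\end{enumerate}
A ball is \emph{covered} if $x(m)$ and $y(m)$ have partners in $\Gamma$ for every $m$ in the ball.
\end{Definition}

Condition \eqref{EQ} is a property of the tangent plane $\{(X_Sz,Y_Sz)\}$ of $\Gamma$, and does not depend on how this plane is parametrized. So if we apply diffeomorphisms $\Phi$ to $x$ and $\Phi^*$ to $y$, and \eqref{AM} persists, we obtain a transport relation with coefficients
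\begin{equation}\label{eq:transform}
(D\Phi)^{-T}G\,(D\Phi^*)^{-1},\qquad\kappa\,\det D\Phi^*/\det D\Phi.
\end{equation}

\begin{Lemma}\label{lem:relation}
The set $\Gamma_p$ is a transport relation with $\theta=|\e|/p$, $G=H(y-x)$ and $\kappa=\rho(x)/\rho^*(y)$.
\end{Lemma}

\begin{proof}
Let $a=x'-x$ and $b=y'-y$ be nonzero. As in \cite{GM}, the two-point monotonicity inequality can be written as
\[
0\le\int_0^1\!\!\int_0^1D^2h(y-x+sb-ta)\,a\cdot b\,ds\,dt.
\]
The integral converges because $p>1$. Since $\|\frac2pH-I\|\le|\e|/p$, we obtain \eqref{AM}. Property (i) was recalled above.

Almost everywhere on $\{V=0\}$ we have $DV=0$, and the first part of \eqref{EQ} is clear. Let $m$ be a density point of $M$ at which $V$ is differentiable and nonzero. Given $z_1,\dots,z_k$ and $z_{k+1}=z_1$, choose points $m+tz_i+o(t)$ in $M$, and expand the cyclical monotonicity inequality to second order in $t$. This gives
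\[
\sum_iX_Sz_i\cdot HY_S(z_i-z_{i+1})\ge0.
\]
A cyclically monotone linear map is symmetric and nonnegative, so this is true of
\[
X_S^THY_S=H+\tfrac12(HS-S^TH)-\tfrac14S^THS.
\]
Thus $HS$ is symmetric, the eigenvalues of $S$ lie in $[-2,2]$, and $\det X_S,\det Y_S\ge0$. Finally, by (i) and the area formula, the mass that the optimal plan gives to the pairs with midpoint in a Borel set $E\subset M$ equals both $\int_E\rho(x(m))\det X_S\,dm$ and $\int_E\rho^*(y(m))\det Y_S\,dm$.
\end{proof}

\section{Excess Estimates}\label{sec:excess}

In this section $\Gamma$ is a transport relation, $\Ball_r(m_0)$ is a covered ball, and all constants depend only on $n$. Let
\[
\cB=\{B\text{ symmetric}:\ \|B\|\le1,\ \det X_B=\det Y_B\}.
\]
For $B\in\cB$, define the excess and the error by
\[
E(r,B)^2=\fint_{\Ball_r(m_0)}\big(|DV-B|^2+\mathbf 1_{\R^n\setminus M}\big),\qquad
\omega(r)=\sup_{M\cap\Ball_r(m_0)}\big(|G-I|+|\kappa-1|\big).
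\]
We say that $\Gamma$ is \emph{$\eta$-close} to an affine map $\ell$ on $\Ball_r(m_0)$ if $|V-\ell|\le\eta r$ and $\dist(\cdot,M)\le\eta r$ on this ball. Since $V$ is Lipschitz, Poincar\'e's inequality shows that if $E(r,B)$ is small, then $\Gamma$ is $\eta$-close to an affine map of slope $B$, with $\eta\to0$ as $E(r,B)\to0$.

\begin{Lemma}\label{lem:local}
Let $\ell$ have slope $B\in\cB$, and let $\Gamma$ be $\eta$-close to $\ell$ on $\Ball_r(m_0)$, with $\eta$ small. If $z\in\Ball_{r/2}(m_0)$ and $(x,y)\in\Gamma$ satisfies $x=z-\ell(z)/2$, then $|y-z-\ell(z)/2|\le C\eta r$. The same holds with the roles of $x$ and $y$ exchanged.
\end{Lemma}

\begin{proof}
Suppose $w=y-z-\ell(z)/2\neq0$, and put $t=C_1\eta r$. Take $(x',y')\in\Gamma$ with midpoint within $\eta r$ of $z+tX_B^{-1}w/|w|$. Then
\[
x'-x=t\,w/|w|+O(\eta r),\qquad y'-y=-w+O(t).
\]
If $C_1$ and $|w|/t$ are both large, these vectors point in nearly opposite directions, which contradicts \eqref{AM}.
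\end{proof}

\begin{Lemma}[Caccioppoli inequality]\label{lem:cacc}
There is $\eta_0>0$ such that if $\omega(r)\le\eta_0$ and $\Gamma$ is $\eta_0$-close on $\Ball_r(m_0)$ to an affine map $\ell$ of slope $B\in\cB$, then
\[
E(r/4,B)^2\le\frac C{r^2}\fint_{\Ball_r(m_0)}|V-\ell|^2+C\omega(r)^2.
\]
\end{Lemma}

\begin{proof}
We may take $r=1$ and $m_0=0$. Put $W=V-\ell$ and
\[
f(m)=m-\tfrac12X_B^{-1}W(m),\qquad g(m)=m+\tfrac12Y_B^{-1}W(m).
\]
Then $x(m)=f-\ell(f)/2$ and $y(m)=g+\ell(g)/2$. With $S=DV$, we have $Df=X_B^{-1}X_S$ and $Dg=Y_B^{-1}Y_S$. Fix $0\le\chi\in C_c^\infty(\Ball_{1/2})$ with $\chi=1$ on $\Ball_{1/4}$, and write $M'=\Ball_1\setminus M$.

Since $f$ is uniformly close to the identity, it has degree one over $\Ball_{1/2}$, and
\[
\int_{\Ball_1}\chi^2(f)\det Df=\int\chi^2.
\]
Moreover, for each $z\in\Ball_{1/2}$ the point $z-\ell(z)/2$ is of the form $x(m)$ with $m\in\Ball_1$, and so it has a partner. The partner is unique for almost every $z$, and by Lemma \ref{lem:local} the midpoint of the pair lies in $\Ball_1$. Thus $f|_{M\cap\Ball_1}$ covers almost every point of $\Ball_{1/2}$ exactly once. Since $\det Df\ge0$ on $M$ by Lemma \ref{lem:det}(c), the area formula gives $\int_{M\cap\Ball_1}\chi^2(f)\det Df=\int\chi^2$ as well. Hence $\int_{M'}\chi^2(f)\det Df=0$. The same argument applies to $g$. As $|\chi^2(f)-\chi^2|+|\chi^2(g)-\chi^2|\le C(\chi|W|+|W|^2)$, we obtain
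\begin{equation}\label{eq:holes}
\Big|\int_{M'}\chi^2\det Df\Big|+\Big|\int_{M'}\chi^2\det Dg\Big|\le C\int_{M'}(\chi|W|+|W|^2).
\end{equation}

Now consider
\[
N_B(S)=\det\frac{Df+Dg}2-\frac{\det Df+\det Dg}2.
\]
By Lemma \ref{lem:det}(a), this is a linear combination of minors of $DW$ of order at least two. Minors are divergences and $DW$ is bounded, so an integration by parts gives
\[
\int\chi^2N_B(S)\le C\int\chi|W|\,|DW|.
\]
On $M$ we have $N_B(S)\ge c|DW|^2-C\omega^2$ by Lemma \ref{lem:det}(c). On $M'$ we have $\det\frac{Df+Dg}2\ge c(1+|DW|^2)$ by Lemma \ref{lem:det}(b). Together with \eqref{eq:holes}, this yields
\[
c\int\chi^2\big(|DW|^2+\mathbf 1_{M'}\big)\le C\int_{\Ball_1}\Big(\chi|W|\big(|DW|+\mathbf 1_{M'}\big)+|W|^2\Big)+C\omega^2,
\]
and Young's inequality finishes the proof.
\end{proof}

\begin{Lemma}\label{lem:decay}
There are $\vartheta\in(0,\frac18)$ and $\eta_1,C>0$ with the following property. If $B\in\cB$, $\|B\|\le\frac12$ and $E(r,B)+\omega(r)\le\eta_1$, then some $B'\in\cB$ satisfies
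\[
|B'-B|\le CE(r,B),\qquad E(\vartheta r,B')\le\tfrac12E(r,B)+C\omega(r).
\]
\end{Lemma}

\begin{proof}
We take $r=1$ and $m_0=0$, and choose $\vartheta$ at the end. If $\omega\ge cE$, then $B'=B$ works with a constant depending on $c$. It therefore suffices to find $B'_j$, for large $j$, along a subsequence of any sequence of relations with $E_j=E(1,B_j)\to0$, $\omega_j/E_j\to0$ and $B_j\to B$.

Let $\ell_j$ be the affine map with slope $B_j$ and the same mean as $V_j$ on $\Ball_1$. Along a subsequence, $U_j=(V_j-\ell_j)/E_j$ converges to some $U$, weakly in $W^{1,2}(\Ball_1)$ and strongly in $L^2$. On $M_j$, the matrix $S=DV_j$ satisfies $S-S^T=O(\omega_j)$ by Lemma \ref{lem:det}(c). Expanding $\det Y_S-\det X_S=O(\omega_j)$ around $B_j$ gives
\[
\tr\big((I-B_j^2/4)^{-1}(S-B_j)\big)=O(|S-B_j|^2+\omega_j).
\]
The complement of $M_j$ in $\Ball_1$ has measure $O(E_j^2)$, and $S$ is bounded there. Dividing by $E_j$ and passing to the limit, we find that $DU$ is symmetric and $\tr((I-B^2/4)^{-1}DU)=0$. So $U$ is the gradient of a solution of a uniformly elliptic equation with constant coefficients. Hence $|DU(0)|+\sup_{\Ball_{1/2}}|D^2U|\le C_0$, with $C_0$ depending only on $n$.

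The matrix $DU(0)$ is tangent to $\cB$ at $B$. By adding a multiple of the identity, we can thus find $B_j'=B_j+E_jDU(0)+o(E_j)$ in $\cB$. We apply Lemma \ref{lem:cacc} on $\Ball_{4\vartheta}$ with the affine map $\ell_j(0)+E_jU(0)+B_j'm$, and get
\[
\limsup_j\frac{E(\vartheta,B'_j)^2}{E_j^2}\le\frac C{\vartheta^2}\fint_{\Ball_{4\vartheta}}|U-U(0)-DU(0)m|^2\le CC_0^2\vartheta^2.
\]
We fix $\vartheta$ so that the right side is less than $\frac14$.
\end{proof}

Iterating the lemma and summing a geometric series gives the form that we will use.

\begin{Corollary}\label{cor:iterate}
Let $N\le\infty$ and $\omega_k=\omega(\vartheta^kr)$. If $E(r,0)+\sum_{k<N}\omega_k$ is sufficiently small, there are $B_0=0,B_1,B_2,\ldots$ in $\cB$ such that the numbers $E_k=E(\vartheta^kr,B_k)$ satisfy, for $k<N$,
\[
E_{k+1}\le\tfrac12E_k+C\omega_k,\qquad E_{k+1}+|B_{k+1}|\le C\Big(E_0+\sum_{i\le k}\omega_i\Big).
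\]
\end{Corollary}

The last lemma of this section allows us to reset the slope to zero.

\begin{Lemma}\label{lem:transfer}
Let $m_0=0$ and $|V(0)|\le r$. Let $P,Q$ be matrices close to $I$ with $PX_B=QY_B$, and suppose that $\Gamma'=\{(Px,Qy):(x,y)\in\Gamma\}$ satisfies \eqref{AM}. Then the excess of $\Gamma'$ about the origin satisfies $E'(r/2,0)\le CE(r,B)$.
\end{Lemma}

\begin{proof}
The map $m\mapsto\frac12(Px(m)+Qy(m))$ is a bi-Lipschitz homeomorphism of $\R^n$ with derivative close to $I$. It takes $M$ onto the midpoint set of $\Gamma'$, and the image of $\Ball_r$ contains $\Ball_{r/2}$. On $M$, the new displacement $Qy(m)-Px(m)$ has derivative $\frac12(P+Q)(DV-B)$. Off the midpoint set, the derivative of the new extension is bounded.
\end{proof}

\section{Evolution of the Slope}\label{sec:slope}

From now on we work along a sequence $p\to2$ with $p\ne2$, and we pass to subsequences freely. The symbol $o(1)$ refers to this limit, and is uniform in all radii and indices that appear. Constants are independent of $p$. For each $p$ we are given a pair $(x_0,y_0)\in\Gamma_p$, and we put
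\[
\kappa_0=\frac{\rho(x_0)}{\rho^*(y_0)},\qquad d=|y_0-x_0|,\qquad\delta=\dist(x_0,\partial\Om)+\dist(y_0,\partial\Om^*),
\]
with $\delta=\infty$ on the torus. Let $\cA_K$ be the set of symmetric matrices $A$ with $K^{-1}I\le A\le KI$ and $\det A=\kappa_0$.

\begin{Definition}
We say that $\Gamma_p$ is \emph{flat at scale $r$ with slope $A$} if
\[
|y-y_0-A(x-x_0)|=o(r)\quad\text{for all }(x,y)\in\Gamma_p\text{ with }\min\{|x-x_0|,|y-y_0|\}\le r.
\]
\end{Definition}

Flatness at scale $r$ implies flatness at scale $cr$ for any fixed $c\in(0,1)$, and it is unaffected by changing the slope by $o(1)$. The standing hypothesis of this section is:
\begin{equation}\label{start}\tag{Flat}
\Gamma_p\text{ is flat at a scale }\bar r\to0\text{ with a slope }\bar A\in\cA_{K_0}.
\end{equation}
We also fix $K\ge2K_0$, on which constants may depend. Along a subsequence, one of two alternatives holds:
\[
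\text{(Int)}\quad\delta\ge c\bar r,\qquad\qquad\text{(Bdy)}\quad\delta=o(\bar r).
\]
In case (Int), one of the two domains contains a ball of radius comparable to $\bar r$ around its base point. By flatness and convexity, so does the other.

\subsection{Local Models}
Let $H_0$ be either $I$ or $H(y_0-x_0)$. In case (Int), put
\[
\Phi(x)=H_0^{1/2}(x-x_0),\qquad\Phi^*(y)=H_0^{1/2}(y-y_0),
\]
and call every positive definite matrix \emph{compatible}.

In case (Bdy), let $x_1$ be a point of $\partial(H_0^{1/2}\Om)$ nearest to $H_0^{1/2}x_0$, and let $\nu$ be the inner normal there. Near $x_1$, this boundary has the form $\{x_1+z+\gamma(z)\nu:z\perp\nu\}$. Put
\[
\Phi(x)=w-\gamma\big(w-(w\cdot\nu)\nu\big)\nu,\qquad w=H_0^{1/2}x-x_1.
\]
Near $x_0$, this map takes $\Om$ to the half-space $\{w\cdot\nu>0\}$, and
\[
D\Phi(x)=H_0^{1/2}+O(|x-x_0|),\qquad\det D\Phi=\det H_0^{1/2},\qquad|\Phi(x_0)|\le C\delta.
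\]
Define $\nu^*$ and $\Phi^*$ from $\Om^*$ and $y_0$ in the same way. We call a positive definite $A$ \emph{compatible} if $A\nu^*$ is a positive multiple of $\nu$. By \eqref{start}, the limit of $\bar A$ maps the limiting tangent half-space of $\Om$ onto that of $\Om^*$. So in both cases there is a compatible $A_0=\bar A+o(1)$ with determinant $\kappa_0$.

Given a compatible $A\in\cA_K$, the \emph{model} $\Gamma^A$ is the set of pairs
\[
(\xi,\zeta)=\big(A^{1/2}\Phi(x),\,A^{-1/2}\Phi^*(y)\big),
\]
where $(x,y)\in\Gamma_p$ and $\min\{|x-x_0|,|y-y_0|\}\le\bar r$. In case (Bdy), both $\xi$ and $\zeta$ lie in the closed half-space with inner normal parallel to $A^{-1/2}\nu$ and to $A^{1/2}\nu^*$. Let $R$ be the orthogonal reflection in its boundary. We then add the mirror pairs $(R\xi,R\zeta)$ to $\Gamma^A$.

The model is a transport relation. To check \eqref{AM}, note that inner products of increments are changed by $o(|x-x'||y-y'|)$. Replacing one of two pairs in the half-space by its mirror image does not decrease the inner product or the lengths of the increments. So \eqref{AM} holds with $\theta=o(1)$. By \eqref{eq:transform}, at the image of a pair with $|x-x_0|+|y-y_0|\le r$, the coefficients are
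\begin{equation}\label{eq:model}
G=A^{-1/2}H_0^{-1/2}H(y-x)H_0^{-1/2}A^{1/2}+O(r),\qquad\kappa=1+O(r^\alpha).
\end{equation}
At the mirror pair they are $RGR$ and $\kappa$.

In the rest of this section, $V$ is the field $\zeta-\xi$ of the model and $m_0$ is the midpoint of the image of $(x_0,y_0)$. In case (Int), $m_0=0$ and $V(0)=0$. In case (Bdy), $|m_0|+|V(0)|\le C\delta$, and by averaging we may choose the extension so that $V(Rm)=RV(m)$. Balls of radius at most $c\bar r$ centered at $0$ or $m_0$ are covered. We pass between $\Gamma_p$ and its models by means of two observations.
\begin{enumerate}[(F1)]
\item By \eqref{start}, the model $\Gamma^{A_0}$ is $o(1)$-close to the zero map on $\Ball_{c\bar r}$. So by Lemma \ref{lem:cacc}, $E(c'\bar r,0)=o(1)$ about either center.
\item Suppose $E(r,B)+|B|=o(1)$ for $\Gamma^A$, either about $m_0$, or about $0$ with $r\ge C_1\delta$ in case (Bdy), where $C_1$ is a large constant. By Lemma \ref{lem:local}, $\zeta-\xi$ is then constant up to $o(r)$ on the pairs with either coordinate within $cr$ of that of the base pair. So $\Gamma_p$ is flat at scale $c'r$ with slope $A$.
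\end{enumerate}

\subsection{Scales Below the Displacement}

\begin{Proposition}\label{prop:frozen}
Assume \eqref{start} and $\bar r\le Cd$. Then $\Gamma_p$ is flat with slope $\bar A$ at every scale $r\le\bar r$.
\end{Proposition}

\begin{proof}
Take $H_0=H(y_0-x_0)$, and consider $\Gamma^{A_0}$ on balls centered at $m_0$. If the midpoint of a mirror pair lies in such a ball, so does the midpoint of the original pair. Since $|H(y-x)-H_0|\le C|\e|r/d$ within distance $r$ of the base pair, \eqref{eq:model} gives $\omega(r)\le C(|\e|r/d+r^\alpha)$. Hence $\sum_k\omega(\vartheta^kc\bar r)=o(1)$. Now apply (F1), Corollary \ref{cor:iterate} with $N=\infty$, and (F2).
\end{proof}

\subsection{Scales Above the Displacement}
Fix a radial function $0\le\psi\in C_c^\infty(\Ball_1)$ with integral one, and let $\Psi\in C_c^\infty(\Ball_1)$ solve $\nabla\Psi=-m\psi$. For any Lipschitz field $V$ with derivative $S=DV$, put $\bar S(r)=\int r^{-n}\psi(m/r)S\,dm$. We have
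\[
r\partial_r\big(r^{-n}\psi(m/r)\big)=r^{-n}(\Delta\Psi)(m/r),
\]
and, in the sense of distributions,
\[
\Delta\partial_lV^i=\sum_j\partial_j\partial_l(\partial_jV^i-\partial_iV^j)+\partial_i\partial_l\Div V.
\]
These give the identity
\begin{equation}\label{eq:identity}
r\bar S'(r)=\int\big(S-S^T+(\tr S)I\big)\,r^{-n}(D^2\Psi)(m/r)\,dm.
\end{equation}
Integrating in polar coordinates, we also note that if $f$ is bounded and homogeneous of degree zero, then
\begin{equation}\label{eq:polar}
\int f\,\partial_i\partial_j\Psi=n\fint_{\Sph^{n-1}}f(\sigma)\sigma_i\sigma_j\,d\sigma\qquad(i\ne j).
\end{equation}

For a positive definite matrix $A\ne I$, define
\begin{gather*}
e_A(m)=\frac{(A^{1/2}-A^{-1/2})m}{|(A^{1/2}-A^{-1/2})m|},\qquad g_A=A^{-1/2}e_A\otimes A^{1/2}e_A,\\
F(A)=\int(g_A-g_A^T)\,D^2\Psi.
\end{gather*}
The function $F$ is continuous by dominated convergence. In Appendix \ref{app:F} we show that $F(A)$ is diagonal in any orthonormal eigenbasis of $A$, and that $\e F(A)$ is the right side of \eqref{eq:ODE}.

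Take $H_0=I$, and set
\[
N=\lceil|\e|^{-1/3}\rceil,\qquad t=\e N\log(1/\vartheta),\qquad r_*=\begin{cases}d&\text{in case (Int)},\\ d+\delta&\text{in case (Bdy)}.\end{cases}
\]
Note that $t\to0$, $\e=o(t)$ and $N^2\e^2=o(\e)$.

\begin{Proposition}\label{prop:drift}
Assume \eqref{start}. There is a finite or infinite sequence $A_0,A_1,\ldots$ of compatible matrices of determinant $\kappa_0$, which stops if it leaves $\cA_K$, such that $A_{j+1}=A_j+o(1)$ and the following hold.
\begin{enumerate}[(a)]
\item If $A_j\in\cA_K$, then $\Gamma_p$ is flat with slope $A_j$ at some scale $r\le\bar r$.
\item If the sequence stays in $\cA_K$, then at every positive scale $r\in[r_*,\bar r]$ the set $\Gamma_p$ is flat with one of the slopes $A_j$. If in addition $r_*=0$, the sequence is infinite.
\item If $j\ge1$, $|A_j-I|\ge1/K$, and $A_{j+1}$ is defined, then
\[
A_j^{-1/2}A_{j+1}A_j^{-1/2}=I+t\,\Pi F(A_j)+o(t).
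\]
Here $\Pi Z=Z$ in case (Int). In case (Bdy), $\Pi Z=\frac12(Z+RZR)$, where $R$ is the reflection of the model $\Gamma^{A_j}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
All balls are centered at the origin. By \eqref{eq:model}, every model satisfies
\begin{equation}\label{eq:omega}
\omega(r)\le C(|\e|+r^\alpha)\qquad\text{for }r_*\le r\le c\bar r.
\end{equation}

\emph{Step 1: construction.} Put $\varrho_0=c'\bar r$ as in (F1), and $\varrho_{j+1}=\frac12\vartheta^N\varrho_j$. Suppose that $A=A_j\in\cA_K$ has been defined, and that $E(\varrho_j,0)=o(1)$ for $\Gamma^A$. For $j=0$ this is (F1). The errors \eqref{eq:omega} at $2N$ consecutive scales add up to $o(1)$. So Corollary \ref{cor:iterate} applies for $2N$ steps, as long as the radius stays above $C_1r_*$, and (F2) gives flatness with slope $A$ at these scales. If $\vartheta^{2N}\varrho_j<r_*$, this covers all remaining scales, and we stop.

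Otherwise, consider the matrix $B_N=o(1)$ reached after $N$ steps. Since $N$ is a negative power of $|\e|$, terms that are exponentially small in $N$ are $O(\e^2)$. The recursion in Corollary \ref{cor:iterate} therefore gives
\begin{equation}\label{eq:EN}
E(\vartheta^N\varrho_j,B_N)\le C|\e|,
\end{equation}
with $C$ independent of $j$. In case (Bdy), the symmetry of $V$ shows that $|B_N-RB_NR|\le C|\e|$. We replace $B_N$ by $\Pi B_N$ plus a multiple of the identity of size $O(\e)$, so that it belongs to $\cB$ and commutes with $R$. This preserves \eqref{eq:EN}. In both cases we now set
\[
A_{j+1}=A^{1/2}\,Y_{B_N}X_{B_N}^{-1}\,A^{1/2}.
\]
This matrix is compatible, has determinant $\kappa_0$, and equals $A+o(1)$.

The model $\Gamma^{A_{j+1}}$ is the image of $\Gamma^A$ under $P=A_{j+1}^{1/2}A^{-1/2}$ and $Q=A_{j+1}^{-1/2}A^{1/2}$. This includes the mirror pairs, because
\[
A^{-1/2}RA^{1/2}=I-2\,\frac{\nu^*\otimes\nu}{\nu\cdot\nu^*}
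\]
and its transpose do not depend on $A$. Since $PX_{B_N}=QY_{B_N}$, Lemma \ref{lem:transfer} shows that the new model satisfies $E(\varrho_{j+1},0)\le C|\e|$. This completes the induction, and proves (a) and (b).

\emph{Step 2: the increment.} Let $j$ be as in (c), and let $\vartheta^N\varrho_j\le r\le\varrho_j$. Then $r^\alpha\le\e^2$ and $r_*=o(r)$. Since $E(\varrho_j,0)\le C|\e|$, Corollary \ref{cor:iterate} gives $E(r,0)\le CN|\e|$. Expanding \eqref{EQ} around $S=0$ and $G=I$, we find on $M\cap\Ball_r$ that
\[
\tr S=O(|S|^2+\e^2),\qquad S-S^T=G^T-G+O(|S|^2+\e^2).
\]
These error terms, and the set $\Ball_r\setminus M$, contribute $O(N^2\e^2)=o(\e)$ to \eqref{eq:identity}.

On $\Ball_r$ we have $V=o(r)$. So at the images of pairs of $\Gamma_p$,
\[
y-x=A^{1/2}\zeta-A^{-1/2}\xi+O(r_*+r^2)=(A^{1/2}-A^{-1/2})m+o(r).
\]
As $A$ stays away from $I$, the direction of $y-x$ differs from $e_A(m)$ by $o(1)$, except on a set of relative measure $o(1)$. By \eqref{eq:model}, $G=I+\e g_A+o(\e)$ in $L^1$ mean over these points. In case (Int), \eqref{eq:identity} becomes
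\[
-r\bar S'(r)=\e F(A)+o(\e).
\]

In case (Bdy), take the inner product of \eqref{eq:identity} with a symmetric matrix $Z$ that commutes with $R$. The integrand is then invariant under $m\mapsto Rm$, so the integral is twice the integral over the half-space containing the original pairs. The limiting integrand $Z:((g_A-g_A^T)D^2\Psi)$ is even in $m$, so twice its integral over a half-space is its integral over $\R^n$. Therefore
\[
-r\,Z:\bar S'(r)=\e\,Z:F(A)+o(\e)|Z|.
\]

Finally, $\bar S(\varrho_j)=O(\e)$, and $\bar S(\vartheta^N\varrho_j)=B_N+O(\e)$ by \eqref{eq:EN}. Integrating in $r$ gives $B_N=t\,\Pi F(A)+o(t)$ in both cases. Since $Y_BX_B^{-1}=I+B+O(|B|^2)$, part (c) follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By Lemma \ref{lem:conv}, we can choose $r_1=r_1(p)\to0$ so slowly that
\begin{equation}\label{eq:r1}
\sup_{\Gamma_p}|y-T_2(x)|=o(r_1).
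\end{equation}
Then \eqref{start} holds at every base pair, with $\bar r=r_1$ and $\bar A=DT_2(x_0)+o(1)$.

\subsection*{Part (i)}
We first show that when $\e<0$, the sequence in Proposition \ref{prop:drift} stays in $\cA_K$, provided $K$ is large in terms of $K_0$. Consider the linear function
\[
\Lambda(A)=\tr(A_0^{-1}A),
\]
whose sublevel sets among positive definite matrices of determinant $\kappa_0$ are compact. Put $Z_j=A_j^{1/2}A_0^{-1}A_j^{1/2}$. In case (Bdy), $Z_j$ maps $A_j^{-1/2}\nu$ to a multiple of $A_j^{1/2}\nu^*$, because $A_0$ is compatible. Hence $Z_j$ commutes with $R$. So in both cases, Proposition \ref{prop:drift}(c) gives
\[
\Lambda(A_{j+1})-\Lambda(A_j)=t\big(Z_j:F(A_j)+o(1)\big).
\]
By Lemma \ref{lem:lyap}, there is $K_1>n$, depending only on $n$ and $K_0$, such that $\Lambda(A_j)\ge K_1$ implies $|A_j-I|\ge1$ and $Z_j:F(A_j)\ge1$. Choose $K$ so that $\Lambda\le K_1+2$ implies membership in $\cA_K$. We have $\Lambda(A_0)=n$, every step changes $\Lambda$ by $o(1)$, and a step starting in $\{\Lambda\ge K_1\}$ decreases $\Lambda$, because $t<0$. Thus $\Lambda(A_j)\le K_1+1$ for all $j$, as claimed.

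Next we show that for any base pairs, along a subsequence,
\begin{equation}\label{eq:allscales}
\Gamma_p\text{ is flat at every scale }r\le r_1,\text{ with slopes in a fixed }\cA_K.
\end{equation}
If $\delta=o(r_1)$, Proposition \ref{prop:drift} in case (Bdy) gives this down to the scale $r_2=\min\{r_1,d+\delta\}$. Otherwise put $r_2=r_1$. If $r_2>0$ and $d=o(r_2)$, then $\delta\ge cr_2$, and Proposition \ref{prop:drift} in case (Int), started at $\bar r=r_2$, takes us down to the scale $d$. If any scales remain, they lie below a constant multiple of $d$, and Proposition \ref{prop:frozen} covers them. The constant $K$ is enlarged at most three times, so \eqref{eq:allscales} holds.

Now suppose that there are exponents $p\uparrow2$ and distinct pairs $(x_0,y_0)$, $(x,y)$ in $\Gamma_p$ for which $|y-y_0|/|x-x_0|$ tends to $0$ or $\infty$. Let $r=\max\{|x-x_0|,|y-y_0|\}$. If $r\ge r_1$, this contradicts \eqref{eq:r1}, since $T_2$ is bi-Lipschitz. If $r\le r_1$, it contradicts \eqref{eq:allscales}. So for $p<2$ close to $2$, the set $\Gamma_p$ is the graph of a uniformly bi-Lipschitz map. Its projections are $\overline\Om$ and $\overline{\Om^*}$, and this proves (i).

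\subsection*{Part (ii)}
It again suffices to prove \eqref{eq:allscales}. We may assume that $x_0\to\bar x$. If $T_2(\bar x)\ne\bar x$, then $d\ge c$, and Proposition \ref{prop:frozen} applies directly. Otherwise $\bar x$ is an interior node, and we are in case (Int).

For a positive definite $A$, let $s_1\ge\dots\ge s_n$ be the logarithms of its eigenvalues, and let $F_i$ be the corresponding diagonal entries of $F(A)$. By Proposition \ref{prop:drift}(c) and Weyl's inequality, one step changes these numbers, up to their order, to
\begin{equation}\label{eq:step}
s_i+tF_i+o(t).
\end{equation}
Consider $\Lambda(A)=\sum_i1/|s_i|$ on the matrices of determinant $\kappa_0$ for which all the $s_i$ have the same sign as those of $A_0$. Its sublevel sets are compact and stay away from $I$, and its minimum is attained at the scalar matrix. Since $1/|s|$ is strictly convex on each half-line, \eqref{eq:pairing} and Lemma \ref{lem:w}(a) show that the derivative of $\Lambda$ along $(F_i)$ is negative unless $A$ is scalar. So this derivative is at most $-c$ on the set $\{\Lambda(A_0)+1\le\Lambda\le\Lambda(A_0)+2\}$. As $t>0$, the sequence $A_j$ cannot cross this set, and it stays in a fixed $\cA_K$. Propositions \ref{prop:drift} and \ref{prop:frozen} now give \eqref{eq:allscales}.

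\subsection*{Part (iii)}
It is enough to consider sequences $p\downarrow2$ along which $T_p$ is continuous on $U$. The map $T_2(x)-x$ has a nondegenerate zero at $\bar x$. By Lemma \ref{lem:conv} and degree theory, $T_p$ has a fixed point $x_0\to\bar x$. We use the base pair $(x_0,x_0)$, so that we are in case (Int) with $r_*=0$.

Fix a large $K$, and let $\Lambda(A)=\sum_i\max\{s_i,0\}$. By Lemma \ref{lem:w}, $|F_i|\le C|s_i|$ on $\cA_K$. So $s_i+tF_i$ has the sign of $s_i$, and \eqref{eq:step} and \eqref{eq:pairing} give
\[
\Lambda(A_{j+1})-\Lambda(A_j)=t\Big(\sum_{s_i>0>s_l}w_{il}+o(1)\Big)\ge t\Big(\frac{\sinh\min\{s_1,-s_n\}}{n+2}+o(1)\Big)
\]
whenever $j\ge1$ and $\min\{s_1,-s_n\}\ge1/K$. Now $ns_1\ge\Lambda$ and $-ns_n\ge\Lambda-\log\kappa_0$. Both right sides are bounded below by a positive constant at $A_1$, because $\bar x$ is a saddle, and they remain so as long as $\Lambda$ increases. By induction, $\Lambda(A_j)$ increases by at least $ct$ at each step, so the sequence must leave $\cA_K$.

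The last $A_j$ in $\cA_K$ has an eigenvalue larger than $K/2$ or smaller than $2/K$. Its determinant is $\kappa_0$, so its largest eigenvalue is at least $cK^{1/(n-1)}$, with $c$ independent of $K$. By Proposition \ref{prop:drift}(a), the Lipschitz constant of $T_p$ on $U$ is at least half of this number when $p$ is close to $2$. Since $K$ is arbitrary, (iii) follows.

\subsection*{Part (iv)}
Let $n=2$, and suppose that $T_p$ is continuous on $U$ along a sequence $p\downarrow2$. Take the fixed point $x_0$ from part (iii) as the origin. Instead of the midpoint, we use
\[
z=(1-\lambda)x+\lambda y,\qquad\lambda=\frac1{1+\sqrt{\kappa_0}}.
\]
By \eqref{AM}, $V=y-x$ is a Lipschitz function of $z$ on $\Gamma_p$, with a constant $L$ independent of $p$. The continuous map $x\mapsto(1-\lambda)x+\lambda T_p(x)$ is uniformly close to a local diffeomorphism. So $V$ is defined on a full disc of fixed radius around the origin, and $V(0)=0$.

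With $S=DV$, the tangent plane of $\Gamma_p$ is parametrized by $I-\lambda S$ and $I+(1-\lambda)S$. The first part of \eqref{EQ} says that $H(V)S$ is symmetric. In the second part the terms containing $\det S$ cancel when $\kappa=\kappa_0$, because $(1-\lambda)^2=\kappa_0\lambda^2$. Writing $e=V/|V|$, and $e=0$ where $V=0$, we obtain almost everywhere
\begin{equation}\label{eq:planar}
\tr S=\tau+O(|z|^\alpha),\qquad S-S^T=\e\,(S^Te\otimes e-e\otimes S^Te),
\end{equation}
where $\tau=(\kappa_0-1)/\sqrt{\kappa_0}$.

Let $\bar S(r)$ be as in \eqref{eq:identity}. Let $B(r)$ be its symmetric part, with eigenvalues $b_1\ge b_2$, so that $b_1+b_2=\tau+O(r^\alpha)$. By \eqref{eq:r1} and an integration by parts,
\[
\bar S(r_1)=(A-I)\big((1-\lambda)I+\lambda A\big)^{-1}+o(1),\qquad A=DT_2(\bar x).
\]
By \eqref{eq:identity} and \eqref{eq:planar}, $|r\bar S'(r)|\le C(\e+r^\alpha)$. So at the radius $r_2=\e^{D}r_1$, for any fixed $D$, we still have $b_1\ge c$ and $b_2\le-c$.

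Next, let $o_r$ be the $L^2$ mean oscillation of $S$ on $\Ball_r$. By \eqref{eq:planar}, $V$ is the sum on $\Ball_r$ of a field with harmonic components and a field whose derivative is $O(\e+r^\alpha)$ in $L^2$ mean. Hence $o_{\vartheta'r}\le\frac12o_r+C(\e+r^\alpha)$ for a small absolute constant $\vartheta'$. If $D$ is large, it follows that $o_r\le C\e$ and $r^\alpha\le\e^2$ for all $r\le r_2$. On such a disc, $S=B(r)+O(\e)$ in $L^2$ mean, and $V(z)=B(r)z+o(r)$.

Suppose that $b_1\ge c/2$ and $b_2\le-c/2$ at some radius $r\le r_2$, and diagonalize $B(r)$. By \eqref{eq:planar},
\[
(S-S^T)_{12}=\e\,(b_1-b_2)\frac{b_1b_2z_1z_2}{|Bz|^2}+o(\e)
\]
in $L^1$ mean on $\Ball_r$. Then \eqref{eq:identity} and \eqref{eq:polar} give
\[
-r\,b_1'(r)=2\e\,(b_1-b_2)|b_1b_2|\fint_{\Sph^1}\frac{\sigma_1^2\sigma_2^2}{|B\sigma|^2}\,d\sigma+o(\e)\ge c'\e.
\]
So $b_1$ increases as $r$ decreases. Since $b_1+b_2=\tau+o(1)$, the conditions $b_1\ge c/2$ and $b_2\le-c/2$ persist for all $r\le r_2$. Hence $b_1(r)\to\infty$ as $r\to0$, which contradicts $\|S\|\le L$. This proves (iv), and completes the proof of the theorem. \qed

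\appendix

\section{Properties of a determinant polynomial}\label{app:det}

For $\|B\|<2$, define
\[
N_B(S)=\det\frac{X_B^{-1}X_S+Y_B^{-1}Y_S}2-\frac{\det(X_B^{-1}X_S)+\det(Y_B^{-1}Y_S)}2.
\]

\begin{Lemma}\label{lem:det}
\begin{enumerate}[(a)]
\item $N_B(S)$ is a linear combination of minors of $S-B$ of order at least two, with coefficients that are smooth in $B$.
\item If $B\in\cB$ and $\|S\|\le3$, the first determinant in $N_B(S)$ is at least $4^{-n}$.
\item Suppose in addition that $S$ satisfies \eqref{EQ}, and that $\omega=|G-I|+|\kappa-1|$ is small. Then $\det X_S\ge0$, $\det Y_S\ge0$, $|S-S^T|\le C\omega$, and
\[
N_B(S)\ge c|S-B|^2-C\omega^2.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Each of the three determinants has the form $\det(I+P(S-B))$. We expand by the Cauchy--Binet formula and note that the constant and linear terms cancel. This gives (a). The first determinant equals $\det(I-BS/4)/\det(I-B^2/4)$, which gives (b).

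For (c), first let $S'$ and $B'$ be symmetric, with $\|S'\|\le2$ and $\|B'\|\le\frac54$. Suppose that both satisfy $\det Y=\kappa'\det X$, with the same $\kappa'>0$. We claim that
\begin{equation}\label{eq:exact}
N_{B'}(S')\ge c|S'-B'|^2.
\end{equation}
If $\det X_{S'}=0$, then $\det Y_{S'}=0$, and $N_{B'}(S')$ equals its first determinant, which is positive. Otherwise, let $\mu_i$ be the eigenvalues of $(Y_{B'}X_{B'}^{-1})^{-1}\,Y_{S'}X_{S'}^{-1}$. This is a product of two positive definite matrices and has determinant one, so $\mu_i>0$ and $\prod\mu_i=1$. Therefore
\[
N_{B'}(S')=\det(X_{B'}^{-1}X_{S'})\Big(\prod_i\frac{1+\mu_i}{2\sqrt{\mu_i}}-1\Big)\ge\frac18\det(X_{B'}^{-1}X_{S'})\sum_i(\log\mu_i)^2.
\]
This is positive unless $S'=B'$, and is at least $c|S'-B'|^2$ when $S'$ is near $B'$. Compactness gives \eqref{eq:exact}.

Now let $S$ be as in (c). Put $J=\frac12(X_S+GY_S)=I+O(\omega)$, and define $S'=S+O(\omega)$ by
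\[
X_{S'}=X_SJ^{-1},\qquad Y_{S'}=GY_SJ^{-1}.
\]
By \eqref{EQ}, $X_{S'}^TY_{S'}$ is symmetric and nonnegative. This means that $S'$ is symmetric and $\|S'\|\le2$, and the first three assertions follow. Moreover, $\det Y_{S'}=\kappa'\det X_{S'}$ with $\kappa'=\kappa\det G=1+O(\omega)$. Adding a multiple of the identity to $B$, we find $B'=B+O(\omega)$ satisfying the same equation. By (a), $|N_B(S)-N_{B'}(S')|\le C\omega(|S-B|+\omega)$, and \eqref{eq:exact} completes the proof.
\end{proof}

\section{Properties of the drift}\label{app:F}

Let $A=\diag(e^{s_1},\dots,e^{s_n})\ne I$ with $s_1\ge\dots\ge s_n$, and put $q_i=2\sinh(s_i/2)$. Then
\[
(g_A-g_A^T)_{ij}=2\sinh\Big(\frac{s_j-s_i}2\Big)\frac{q_iq_jm_im_j}{\sum_lq_l^2m_l^2}.
\]
This vanishes for $i=j$. For $i\ne j$ it is odd in $m_i$ and $m_j$, and even in the other variables. By parity and \eqref{eq:polar}, $F(A)=\diag(F_1,\dots,F_n)$, where
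\[
F_i=\sum_{j\ne i}k_{ij}\sinh\frac{s_j-s_i}2,\qquad k_{ij}=2n\fint_{\Sph^{n-1}}\frac{q_iq_j\sigma_i^2\sigma_j^2}{\sum_lq_l^2\sigma_l^2}\,d\sigma.
\]
For $i<j$, write $w_{ij}=k_{ij}\sinh\frac{s_j-s_i}2$. Then for any real numbers $z_i$,
\begin{equation}\label{eq:pairing}
\sum_iz_iF_i=\sum_{i<j}w_{ij}(z_i-z_j).
\end{equation}

\begin{Lemma}\label{lem:w}
Let $i<j$ and $s=\min\{|s_i|,|s_j|\}$. If $s=0$, then $w_{ij}=0$. Moreover:
\begin{enumerate}[(a)]
\item if $s_is_j>0$, then $-n\min\{1,s\}\le w_{ij}\le0$, and $w_{ij}<0$ unless $s_i=s_j$;
\item if $s_i>0>s_j$, then $0<w_{ij}\le2n\sinh s$;
\item if $s_1>0>s_n$, then $w_{1n}\ge\frac1{n+2}\sinh\min\{s_1,-s_n\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The signs are clear. Let $a=\frac12\max\{|s_i|,|s_j|\}$ and $b=\frac12s$. Keeping only one term in the denominator gives $|k_{ij}|\le2n\sinh b/\sinh a$. Now (a) follows from $\sinh(a-b)\le e^{-b}\sinh a$, and (b) follows from $\sinh(a+b)\le2\sinh a\cosh b$.

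For the pair $(1,n)$, the denominator is at most $4\sinh^2a$, and the mean of $\sigma_1^2\sigma_n^2$ is $1/(n(n+2))$. Hence $|k_{1n}|\ge\frac2{n+2}\sinh b/\sinh a$, and (c) follows from $\sinh(a+b)\ge\sinh a\cosh b$.
\end{proof}

\begin{Lemma}\label{lem:lyap}
Let $K^{-1}I\le A_0\le KI$. There is $K_1=K_1(n,K)$ such that every positive definite $A$ with $\det A=\det A_0$ and $\tr(A_0^{-1}A)\ge K_1$ satisfies $|A-I|\ge1$ and
\[
\big(A^{1/2}A_0^{-1}A^{1/2}\big):F(A)\ge1.
\]
\end{Lemma}

\begin{proof}
Diagonalize $A$. Since $\sum s_i$ is bounded, both $s_1$ and $-s_n$ are large when $K_1$ is large. The diagonal entries $z_i$ of $A^{1/2}A_0^{-1}A^{1/2}$ satisfy $e^{s_i}/K\le z_i\le Ke^{s_i}$. We estimate the terms of \eqref{eq:pairing} by Lemma \ref{lem:w}.

If $s_is_j\ge0$, then $|w_{ij}|\le n$, and the term is at least $-nKe^{s_1}$. If $s_i>0>s_j$, then $0<w_{ij}\le ne^{s_i}$ and $z_j\le K$, which gives the same lower bound. For the pair $(1,n)$ we use $z_1-z_n\ge e^{s_1}/(2K)$ instead. Altogether,
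\[
\sum_iz_iF_i\ge e^{s_1}\Big(\frac{\sinh\min\{s_1,-s_n\}}{2K(n+2)}-n^3K\Big),
\]
which is at least $1$ if $K_1$ is large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} F. Abedin and J. Kitagawa, \emph{A perturbative approach to the parabolic optimal transport problem for non-MTW costs}, arXiv preprint (2021).

\bibitem{AA} G. Alberti and L. Ambrosio, \emph{A geometrical approach to monotone functions in $\R^n$}, Math. Z. \textbf{230} (1999).

\bibitem{Caffarelli92} L. A. Caffarelli, \emph{The regularity of mappings with a convex potential}, J. Amer. Math. Soc. \textbf{5} (1992).

\bibitem{Caffarelli96} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials II}, Ann. of Math. \textbf{144} (1996).

\bibitem{CGN} L. A. Caffarelli, M. d. M. Gonz\'alez and T. Nguyen, \emph{A perturbation argument for a Monge--Amp\`ere type equation arising in optimal transportation}, Arch. Ration. Mech. Anal. \textbf{212} (2014).

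\bibitem{CF15} S. Chen and A. Figalli, \emph{Boundary $\varepsilon$-regularity in optimal transportation}, Adv. Math. \textbf{273} (2015).

\bibitem{CF16} S. Chen and A. Figalli, \emph{Stability results on the smoothness of optimal transport maps with general costs}, J. Math. Pures Appl. \textbf{106} (2016).

\bibitem{Cordero} D. Cordero-Erausquin, \emph{Sur le transport de mesures p\'eriodiques}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{329} (1999).

\bibitem{DS} P. Daskalopoulos and O. Savin, \emph{On Monge--Amp\`ere equations with homogeneous right-hand sides}, Comm. Pure Appl. Math. \textbf{62} (2009).

\bibitem{DPF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{121} (2015).

\bibitem{GMc} W. Gangbo and R. J. McCann, \emph{The geometry of optimal transportation}, Acta Math. \textbf{177} (1996).

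\bibitem{GK} M. Goldman and L. Koch, \emph{Partial regularity for optimal transport with $p$-cost away from fixed points}, arXiv:2407.08846.

\bibitem{GKT} M. Goldman, L. Koch and D. Trevisan, \emph{Large-scale regularity theory for optimal $p$-transport maps and application to concentration in the matching problem}, arXiv:2611.25660.

\bibitem{GO} M. Goldman and F. Otto, \emph{A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020).

\bibitem{GM} C. E. Guti\'errez and A. Montanari, \emph{$L^\infty$-estimates in optimal transport for non quadratic costs}, Calc. Var. Partial Differential Equations \textbf{61} (2022).

\bibitem{IM} T. Iwaniec and J. J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana \textbf{5} (1989).

\bibitem{Koch} L. Koch, \emph{Geometric linearisation for optimal transport with strongly $p$-convex cost}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

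\bibitem{LL} S.-C. Lee and T. Lee, \emph{The $C^{p'}$-regularity conjecture near $p=2$}, arXiv:2609.09966.

\bibitem{Loeper} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. \textbf{202} (2009).

\bibitem{MTW} X.-N. Ma, N. S. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. \textbf{177} (2005).

\bibitem{McCann97} R. J. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. \textbf{128} (1997).

\bibitem{McCann01} R. J. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem{MPW} R. J. McCann, B. Pass and M. Warren, \emph{Rectifiability of optimal transportation plans}, Canad. J. Math. \textbf{64} (2012).

\bibitem{MO} T. Miura and F. Otto, \emph{Sharp boundary $\varepsilon$-regularity of optimal transport maps}, Adv. Math. \textbf{381} (2021).

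\bibitem{OPR} F. Otto, M. Prod'homme and T. Ried, \emph{Variational approach to regularity of optimal transport maps: general cost functions}, Ann. PDE \textbf{7} (2021).

\bibitem{Warren} M. Warren, \emph{Regularity for a log-concave to log-concave mass transfer problem with near Euclidean cost}, Comm. Anal. Geom. \textbf{19} (2011).

\end{thebibliography}

\end{document}
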